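# Essential normality, index and the Helton–Howe trace for arbitrary analytic varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the quotient of a weighted Bergman space on a strongly pseudoconvex domain by any coherent analytic submodule defined near the closure. We prove the Arveson–Douglas conjecture for these quotients at the weak Schatten endpoint. We identify their K-homology class, which solves Douglas's index problem. For generically reduced quotients we prove the Helton–Howe trace formula. The variety may be singular on the boundary and tangent to it.

## 1. Introduction

### 1.1 Results

Let $\Omega\subset\mathbb C^n$ be a smoothly bounded strongly pseudoconvex domain. Fix a smooth defining function $\rho$, strictly plurisubharmonic near $\overline\Omega$, with $\delta:=-\rho\le1$. Fix $t>-1$, put $d\mu=\delta^t\,dm$, and let $A^2\subset L^2=L^2(\Omega,\mu;\mathbb C^r)$ be the Bergman space.

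Let $\mathcal I\subset\mathcal O^r$ be any coherent subsheaf near $\overline\Omega$. Put
$$\mathcal F=\mathcal O^r/\mathcal I,\quad V=\operatorname{supp}\mathcal F,\quad W=V\cap\Omega,\quad d=\dim W,\quad X=\overline W\cap\partial\Omega .$$
Let $M\subset A^2$ consist of the sections of $\mathcal I$, and let $Q=A^2\ominus M$. Write $P$ for the projection of $L^2$ onto $Q$, and $T_f=Pf|_Q$. We assume $d\ge1$, since otherwise $Q$ is finite dimensional. Singular values are denoted by $s_k$ and Schatten classes by $\mathcal S^p$.

**Theorem A.** *For Lipschitz functions $f,g$ on $\overline\Omega$,*
$$s_k([P,f])=O(k^{-1/(2d)}),\qquad s_k(T_fT_g-T_{fg})=O(k^{-1/d}).$$
*In particular $[T_{z_i}^*,T_{z_j}]\in\mathcal S^p$ for all $p>d$. The map $f\mapsto T_f$ induces a $*$-homomorphism from $C(X)$ to the Calkin algebra, hence a class $[Q]\in K_1(X)$.*

Let $[\mathcal F]\in K_0(W)$ be the Baum–Fulton–MacPherson class [BFM] in locally finite K-homology. Let $\partial:K_0(W)\to K_1(X)$ be the boundary map. Conventions are given in §5.

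**Theorem B.** $[Q]=\partial[\mathcal F]$ *in $K_1(X)$.*

Call $\mathcal F$ *generically reduced* if the ideal of $V$ annihilates it at generic points of each $d$-dimensional component $Y$ of $W$. The structure sheaf of any reduced variety has this property. Write $\int_{\mathcal F}=\sum_Y m_Y\int_Y$, where $m_Y$ is the generic rank of $\mathcal F$ on $Y$. Write $[T_1,\dots,T_k]=\sum_\pi\operatorname{sgn}(\pi)T_{\pi(1)}\cdots T_{\pi(k)}$.

**Theorem C.** *If $\mathcal F$ is generically reduced and $f_1,\dots,f_{2d}\in C^2(\overline\Omega)$, then $[T_{f_1},\dots,T_{f_{2d}}]$ is trace class, and*
$$\operatorname{Tr}[T_{f_1},\dots,T_{f_{2d}}]=\frac{d!}{(2\pi i)^d}\int_{\mathcal F}df_1\wedge\dots\wedge df_{2d}.$$

The hypothesis cannot be dropped. For $\mathcal I=(z_1^2)$ on the ball of $\mathbb C^2$ with $t=0$, we have $d=1$, and $[T_{z_1}^*,T_{z_1}]$ has eigenvalues $\pm1/(k+3)$, $k\ge0$. This example also attains the rate in Theorem A.

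**Corollary D.** *Let $J\subset\mathbb C[z]^r$ be graded, with generically reduced quotient of dimension $d\ge1$. Let $S$ be the compressed shift on the quotient by $J$ of the $\mathbb C^r$-valued space on the ball with kernel $(1-\langle z,w\rangle)^{-\alpha}$, $\alpha>0$. Then Theorem C holds with $T_{f_j}$ replaced by $f_j(S,S^*)$, for any noncommutative polynomials $f_j$. This includes the Hardy and Drury–Arveson spaces.*

### 1.2 Previous results

*Essential normality.* Bruce–Dor-On [BD] and Ding–Fang–Tang [DFT1] recently proved the conjecture for graded polynomial modules on the ball. Ding–Fang–Tang [DFT2] obtained $p>d$ for all polynomial modules on the ball, with $d$ the algebraic dimension. They note that their estimate does not give the weak endpoint. For analytic varieties, Ding [Di], following Engliš–Eschmeier [EE], obtained $p>d$ when $V$ is smooth on $\partial\Omega$ and transversal to it.

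Theorem A removes algebraicity, smoothness and transversality, and reaches the endpoint. It contains the weighted Bergman case of the geometric Arveson–Douglas conjecture as stated in [Di]. Unlike [DFT2] and [Di], we do not treat ungraded Hardy or Drury–Arveson quotients.

*Index.* Douglas [Do] proposed that $[Q]$ should be a fundamental class for singular varieties. Douglas–Tang–Yu [DTY] proved this for complete intersections that are smooth and transversal at the sphere. Douglas–Jabbari–Tang–Yu [DJTY] treated monomial ideals. Theorem B has no restriction on the sheaf.

*Trace.* Helton and Howe [HH] proved the formula for the ball. Tang–Wang–Zheng [TWZ] proved it for all weights and $C^2$ symbols, and proposed extending it to strongly pseudoconvex domains and quotient modules. Fang–Wang–Xia [FWX] treated a class of submodules. Answering a question of Wang and Xia, Ding [Di] proved trace class membership for smooth transversal quotients with holomorphic and antiholomorphic symbols. Theorem C gives both membership and the value for every reduced variety. The case $J=0$ of Corollary D on the Drury–Arveson space has been studied by J. Xia and is not claimed as new.

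### 1.3 Method

The main new tool is a division theorem for analytic modules that is uniform under degenerating rescalings (§2). It yields a sampling inequality for $Q$ (§3), from which all operator estimates follow. We compute the trace from the index theorem and then show that the singular set does not contribute.

In the polynomial setting, limiting ideals appear in [BD], and uniform division with varying coefficient metrics appears in [DFT1, DFT2]. Those arguments rest on Hilbert functions and Hilbert schemes. Ours combines Grauert–Hironaka division with a Noetherian normalization device of Denef and van den Dries [DD]. The Koszul families of §5 follow Levy [L]. Viewing the trace as a current goes back to [HH].

We use freely Cartan's theorems on Stein neighborhoods of $\overline\Omega$, Lelong's results on integration over analytic sets, and the Łojasiewicz inequality. Dividing $\mathcal F$ by its sections supported on components of $V$ that miss $\Omega$ changes nothing over $\Omega$. So we may assume that every component of $V$ meets $\Omega$, and hence $\dim V=d$.

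## 2. Uniform division

Let $f_1,\dots,f_\ell:U\to\mathbb C^r$ be holomorphic and generate a sheaf $\mathcal J$. Fix a compact set $K\subset U$ and an integer $L\ge1$. Let $\mathbb B$ be the unit ball, and put
$$\mathcal P_m=\Big\{\sum p_if_i:\ p_i\in\mathbb C[z],\ \deg p_i\le m\Big\}.$$
A *rescaling* consists of $0<\varepsilon\le1$, a point $w$, and matrices $A\in GL_n$, $B\in GL_r$ with
$$w+A\overline{\mathbb B}\subset K,\quad \|A\|\le\varepsilon,\quad\|B\|\le1,\quad \|A^{-1}\|,\|B^{-1}\|\le\varepsilon^{-L}.$$
Write $\tilde g(\zeta)=Bg(w+A\zeta)$.

**Lemma 1.** *There exist $m,C,\theta>0$ with the following property. For every rescaling there are at most $C$ elements $g_j\in\mathcal P_m$, with $\sup_{\mathbb B}|\tilde g_j|\le1$, such that each bounded section $f$ of $\mathcal J$ on $w+A\mathbb B$ satisfies*
$$\tilde f=\sum c_j\tilde g_j\ \text{ on }\theta\mathbb B,\qquad c_j\text{ holomorphic},\quad|c_j|\le C\sup_{\mathbb B}|\tilde f|.$$

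*Proof.* Suppose not. For each $\nu\in\mathbb N$ choose a rescaling that fails for $m=C=\nu$ and $\theta=1/\nu$. Fix a nonprincipal ultrafilter. Limits and the words "almost all" refer to it.

A *parameter list* is a bounded sequence $s_\nu$ in some $\mathbb C^k$ whose coordinates include the entries of
$$\varepsilon,\quad w,\quad A/\varepsilon,\quad B,\quad \varepsilon^LA^{-1},\quad \varepsilon^LB^{-1}.$$
Let $s_\infty$ be its limit. The holomorphic germs at $s_\infty$ that vanish at almost all $s_\nu$ form a prime ideal. This ideal defines an irreducible germ $S$ containing almost all $s_\nu$. Let $\mathcal R$ be the local ring of $S$, and $\mathcal R\{\zeta\}$ that of $S\times\mathbb C^n$ at $(s_\infty,0)$. Adding coordinates to the list embeds $\mathcal R$ in the new ring.

For $G\in\mathcal R\{\zeta\}^r$ write $G_\nu=G(s_\nu,\cdot)$, including $\nu=\infty$. Put $F_i=Bf_i(w+A\zeta)$ and
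$$\mathcal N=\Big\{G\in\mathcal R\{\zeta\}^r:\ bG\in\sum\mathcal R\{\zeta\}F_i\ \text{ for some }0\ne b\in\mathcal R\Big\}.$$
The module $\mathcal N_\infty=\{G_\infty:G\in\mathcal N\}\subset\mathbb C\{\zeta\}^r$ can only grow when the list is enlarged. By Noetherianity we may choose the list so that **no enlargement changes $\mathcal N_\infty$**.

*Step 1. $\mathcal N$ has finitely many generators $G^l$ such that, for some $m$ and almost all $\nu$, the $G^l_\nu$ are rescalings of elements of $\mathcal P_m$ and are uniformly bounded on $\mathbb B$.*

Over $S^*=S\cap\{\varepsilon\ne0\}$ the matrices $A$ and $B$ are invertible. There a change of variables identifies $\mathcal O^r_{S\times\mathbb C^n}/(F_i)$ with the pullback of $\mathcal O^r/\mathcal J$ to $S^*\times U$. This sheaf is flat over $S^*$. A nonzero $b\in\mathcal R$ is a nonzerodivisor at all nearby points of $S$. Hence the class of any $G\in\mathcal N$ is supported in $\{\varepsilon=0\}$. By the Nullstellensatz, $\varepsilon^NG=\sum c_iF_i$ for some $N$.

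Write $F_i=F_i^0+\varepsilon^NF_i^1$, where $F_i^0$ is the Taylor polynomial in $\zeta$ of degree less than $N$. Then $F_i^1\in\mathcal R\{\zeta\}^r$, and the $F^1_{i,\nu}$ are uniformly bounded on $\mathbb B$. With $G'=G-\sum c_iF_i^1$, the pair $(c,G')$ solves
$$\varepsilon^NG'=\sum c_iF_i^0 .$$
This linear system has coefficients in $\mathcal R[\zeta]$. The ring $\mathcal R\{\zeta\}$ is flat over $\mathcal R[\zeta]$, because it has the same completion as the localization at $(s_\infty,0)$. So $(c,G')$ is an $\mathcal R\{\zeta\}$-combination of polynomial solutions $(c^l,G'^l)$. Then $G$ is the same combination of the elements
$$G^l=G'^l+\sum c_i^lF_i^1=\varepsilon^{-N}\sum c_i^lF_i\in\mathcal N .$$
The first expression gives boundedness, and the second gives membership in $\mathcal P_m$. Apply this to a finite generating set of $\mathcal N$.

*Step 2. Division with remainder.*

Give the variables $\zeta_j$ and the basis vectors of $\mathbb C^r$ positive, rationally independent weights. The initial monomial of a series is its monomial of least weight. By Dickson's lemma, choose $H_1,\dots,H_k\in\mathcal N$ such that the initial monomials $e_j$ of the $H_{j,\infty}$ have coefficient one and generate all initial monomials of $\mathcal N_\infty$. Call a monomial *standard* if no $e_j$ divides it. Write each other monomial in one fixed way as $\zeta^\alpha e_j$.

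Use the norm $\|\sum a_\beta\beta\|=\sum|a_\beta|\tau^{\operatorname{wt}\beta}$, where $\beta$ runs over monomials. Fix $\tau$ small. Then $\|H_j(s,\cdot)-e_j\|\le\frac12\|e_j\|$ for $s$ near $s_\infty$. Consider the operator that fixes standard monomials and sends $\zeta^\alpha e_j$ to $\zeta^\alpha H_j(s,\cdot)$. It is within $\frac12$ of the identity. Inverting it gives
$$f=\sum c_jH_j(s,\cdot)+\operatorname{Rem}_sf,\qquad\|c_j\|\lesssim\|f\|, \tag{1}$$
where $\operatorname{Rem}_sf$ contains only standard monomials. These maps are bounded and linear in $f$, and holomorphic in $s$.

*Step 3. For almost all $\nu$, $\operatorname{Rem}_{s_\nu}(e^{y\cdot\zeta}F_{i,\nu})=0$ for all $i$ and all $|y|\le1$.*

Otherwise choose one index $i$ and violating points $y_\nu$, and add $y$ to the list. Then
$$T=\operatorname{Rem}_s(e^{y\cdot\zeta}F_i)=\sum T_\beta(s)\beta$$
is a nonzero element of $\mathcal N$. The ideal of $\mathcal R$ generated by its coefficients is generated by finitely many nonzero ones, $T_{\beta_1},\dots,T_{\beta_h}$. Krull's intersection theorem gives $T=\sum T_{\beta_l}U_l$ with $U_l\in\mathcal R\{\zeta\}^r$.

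We may assume that $|T_{\beta_1}(s_\nu)|$ is the largest of these for almost all $\nu$. Add the bounded ratios $q_l=T_{\beta_l}/T_{\beta_1}$ to the list. Now $T=T_{\beta_1}U$, where $U=\sum q_lU_l$ belongs to $\mathcal N$. Since $\mathcal R$ is a domain, $U$ contains only standard monomials and its $\beta_1$-coefficient is $1$. So $U_\infty$ is a nonzero element of $\mathcal N_\infty$ whose initial monomial is standard. This is impossible.

*Conclusion.* Differentiating in $y$ shows that $\operatorname{Rem}_{s_\nu}$ kills all polynomial multiples of the $F_{i,\nu}$. By Cartan's Theorem B and Taylor approximation, it kills $\tilde f$ for every section $f$ of $\mathcal J$ on $w_\nu+A_\nu\mathbb B$. Express the $H_j$ in (1) through the $G^l$. This gives the assertion for almost all $\nu$ with constants independent of $\nu$, contradicting the choice of the rescalings. ∎

## 3. A resolution and a sampling inequality

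### 3.1 Geometry

Put $\gamma=n+1+t$, and define
$$|\xi|_w^2=\frac{|\xi|^2}{\delta(w)}+\frac{|\partial\rho(w)\xi|^2}{\delta(w)^2},\qquad B(w,\theta)=\{z:|z-w|_w<\theta\},$$
$$\Phi(z,w)=\delta(w)+|\partial\rho(w)(z-w)|+|z-w|^2,\qquad\Lambda(z,w)=\Phi(z,w)/\delta(w).$$
Taylor's formula gives $\delta(z)\lesssim\Phi(z,w)\approx\Phi(w,z)$, and
$$1+|z-w|_w\lesssim\Lambda(z,w)\lesssim(1+|z-w|_w)^2,\qquad|\xi|_w\lesssim\Lambda(z,w)|\xi|_z. \tag{2}$$
We use the standard Forelli–Rudin estimate
$$\int_\Omega\delta(z)^b\,\Phi(z,w)^{-(n+1+b+c)}\,dm(z)\lesssim\delta(w)^{-c}\qquad(b>-1,\ c>0). \tag{3}$$

Fix $\theta_0<\frac12$ so small that $B(w,4\theta_0)\subset\Omega$, and that on this ball $\delta$ and the metric are within a factor $2$ of their values at $w$. For $\theta\le\theta_0$, choose a maximal set $\Gamma_\theta$ for which the balls $B(a,\theta/20)$ are disjoint. Then the balls $B(a,\theta/4)$ cover $\Omega$, and the balls $B(a,2\theta)$ have multiplicity at most $N_0$, independent of $\theta$. Let $\mathcal U_\theta=\{B(a,\theta)\}_{a\in\Gamma_\theta}$.

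A *moderate space* is a finite-dimensional space $E$ with Hilbert norms $\|\cdot\|_w$, continuous in $w\in\Omega$, such that $\|e\|_z\lesssim\Lambda(z,w)^L\|e\|_w$ for some $L$. Let $\mathcal D^q(E)$ be the space of $E$-valued $(0,q)$-forms $\phi$ with $\phi,\bar\partial\phi\in L^2(\mu)$, measured with $|\cdot|_w$ and $\|\cdot\|_w$. Let $A(E)\subset\mathcal D^0(E)$ be the holomorphic functions.

**Lemma 2.** *The complex $\mathcal D^\bullet(E)$ is exact in positive degrees, and $\mathcal O(\overline\Omega)\otimes E$ is dense in $A(E)$.*

*Proof.* Fornæss's embedding into a strictly convex domain [F], together with Hefer's lemma, provides a defining function $-\delta_1$ and a smooth map $H(z,w)$ near $\overline\Omega\times\overline\Omega$ with the following properties. The map $H$ is holomorphic in $z$, $H(w,w)=-\partial\delta_1(w)$, and on $\overline\Omega\times\overline\Omega$
$$v(z,w):=\delta_1(w)+H(z,w)\cdot(w-z)\quad\text{satisfies}\quad 2\operatorname{Re}v\ge\delta_1(z)+\delta_1(w)+c|z-w|^2. \tag{4}$$
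Thus $|v|\approx\Phi$. Let $\omega=-\delta_1(w)^{-1}\sum H_j\,dw_j$. Let $\sigma$ be the $(1,0)$-form dual to $w-z$ in the metric $|\cdot|_w$.

The weighted Koppelman formula of Berndtsson and Andersson [BA] states that $\phi=\bar\partial\mathcal K\phi+\mathcal K\bar\partial\phi+\mathcal P\phi$ for compactly supported smooth forms. For any $N$, the kernels are
$$\mathcal K=\sum_{k<n}c_k\Big(\frac{\delta_1(w)}v\Big)^{N+k}\frac{\sigma\wedge(\bar\partial\omega)^k\wedge(\bar\partial\sigma)^{n-1-k}}{|z-w|_w^{2(n-k)}},\qquad\mathcal P=c_n\Big(\frac{\delta_1(w)}v\Big)^{N+n}(\bar\partial\omega)^n .$$
The operator $\mathcal P$ vanishes in positive degrees.

In the metric at $w$ we have $|\sigma|=|z-w|_w$ and $|\bar\partial\sigma|+|\bar\partial\omega|\lesssim\Lambda$. Passing to the norms at $z$ costs a fixed power of $\Lambda$, by (2) and moderation. Both kernels are therefore bounded, with respect to $dm(w)$, by a multiple of
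$$(1+|z-w|_w^{1-2n})\,\Lambda(z,w)^{C-N}\,\delta(w)^{-n-1},$$
with $C$ independent of $N$. For large $N$, Schur's test with $\delta^{-(1+t)/2}$ and (3) shows that both operators are bounded on $L^2(\mu)$.

The cutoffs $\chi(\delta/\varepsilon)$ have uniformly bounded differentials in our metric. So the formula extends to $\mathcal D^\bullet(E)$, which proves exactness. Finally, $\mathcal P$ fixes $A(E)$ and maps compactly supported functions into $\mathcal O(\overline\Omega)\otimes E$. ∎

**Lemma 3.** *Let $E$ be moderate and let $\mathcal J\subset\mathcal O\otimes E$ be coherent near $\overline\Omega$. There is a moderate space $E'$ of sections generating $\mathcal J$ near $\overline\Omega$, with $\|g(w)\|_w\lesssim\|g\|'_w$, that has the following property. For each $\theta\le\theta_0$ there are $\theta_1,C>0$ such that every bounded section $f$ of $\mathcal J$ on $B(w,\theta)$ has a lift $c$ to $\mathcal O\otimes E'$ on $B(w,\theta_1)$ with $\sup\|c\|'_w\le C\sup\|f\|_w$.*

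*Proof.* Comparison with a fixed base point gives $\delta(w)^L|e|\lesssim\|e\|_w\lesssim|e|$. Choose $A$ with $B(w,\theta)=w+A\mathbb B$. Choose $B$ so that $|Be|$ is a fixed small multiple of $\|e\|_w$. With $\varepsilon=\theta\delta(w)^{1/2}$ these are rescalings, for an exponent independent of $w$ and $\theta$.

Take $E'=\mathcal P_m$ from Lemma 1. Let $\|g\|_w'^{\,2}$ be the Lebesgue average of $\|g(\cdot)\|_w^2$ over $B(w,\theta_0)$. We claim that
$$\|g(z)\|_w\le C_\theta(1+|z-w|_w)^{2k}\sup_{B(w,\theta)}\|g\|_w\qquad(g\in E',\ z,w\in\Omega) \tag{5}$$
for some $k$.

By applying linear functionals, it suffices to prove this for $g$ in a fixed finite-dimensional space of scalar functions. By compactness there is $k$ such that the $k$-jet at every $w\in\overline\Omega$ uniformly dominates a fixed norm $\|g\|$. If the supremum in (5) is $1$, Cauchy's estimates give $\|g\|\lesssim_\theta\delta(w)^{-k}$. They also bound the Taylor polynomial of degree less than $2k$ by the right side of (5). The remainder is $O(\|g\|\,|z-w|^{2k})=O_\theta(|z-w|_w^{2k})$. This proves (5).

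By (5), (2) and the mean value inequality, $E'$ is moderate and evaluation is bounded. By (5), the generators in Lemma 1 satisfy $\|g_j\|'_w\lesssim_\theta1$. Take $c=\sum c_j\otimes g_j$. ∎

### 3.2 Patching

Start with $E_0=\mathbb C^r$ and $\mathcal I_0=\mathcal I$. Apply Lemma 3 repeatedly, letting $\mathcal I_{j+1}$ be the kernel of $\mathcal O\otimes E_{j+1}\to\mathcal I_j$. This gives a resolution $\mathcal O\otimes E_\bullet\to\mathcal F$.

Write $B_a=B(a,\theta_0)$ and $2B_a=B(a,2\theta_0)$, and put
$$\Gamma=\{a\in\Gamma_{\theta_0}:B_a\cap V\ne\emptyset\}.$$
Let $\Pi:L^2\to A^2$ be the Bergman projection. Let $R_af$ be the component of $\Pi f|_{B_a}$ orthogonal to the sections of $\mathcal I$ in $L^2(B_a,\mu)^r$. These define a bounded operator
$$R=(R_a):L^2\to\mathcal L=\bigoplus_{a\in\Gamma}L^2(B_a,\mu)^r .$$

**Proposition 4.** *The sequence $\cdots\to A(E_1)\to A(E_0)\to Q\to0$ is exact, and $\|Rf\|\approx\|Pf\|$ for $f\in L^2$.*

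*Proof.* Give alternating Čech cochains of $\mathcal U_\theta$ the $\ell^2$-sum of their $L^2(\mu)$ norms.

First, every cocycle of positive degree with values in $\mathcal O\otimes E_j$ is a coboundary, with a norm bound. This follows from Lemma 2 by the Čech–Dolbeault double complex. In one direction the complex is exact by a partition of unity with differentials $O(1/\theta)$. In the other it is exact by Hörmander's $L^2$ theorem on the intersections, which are convex and uniformly bounded after rescaling.

Second, every $\mathcal I_j$-valued cochain lifts boundedly to $\mathcal O\otimes E_{j+1}$ on a finer cover $\mathcal U_{\theta'}$. To see this, refine by sending $a'\in\Gamma_{\theta'}$ to a point $a$ with $a'\in B(a,\theta/4)$. If $\theta'\ll\theta$ and $a_0'$ is a vertex of a simplex of the finer cover, then $B(a'_0,\theta/16)$ lies in the corresponding coarse intersection. Apply the mean value inequality and Lemma 3 at $a_0'$.

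We claim that, for all $j\ge0$ and $q\ge1$, an $\mathcal I_j$-valued $q$-cocycle $c$ is a coboundary with a norm bound, after a refinement independent of $c$. For $q\ge N_0$ there are no nonzero cochains. We descend on $q$. Lift $c$ to $\hat c$. The coboundary of $\hat c$ is an $\mathcal I_{j+1}$-valued $(q+1)$-cocycle, so it is the coboundary of an $\mathcal I_{j+1}$-valued cochain $b$. Then $\hat c-b$ is a cocycle, hence a coboundary by the first paragraph. Its image is $c$. This proves the claim.

To prove exactness, take a section of $\mathcal I_j$ in $A(E_j)$. Lift it locally, and correct the lifts using the claim for $(j+1,1)$.

Clearly $R=RP$. Let $f\in Q$, and put $c_a=R_af$ for $a\in\Gamma$ and $c_a=0$ otherwise. Each $f-c_a$ is a section of $\mathcal I$ on $B_a$, so the differences $c_a-c_{a'}$ form an $\mathcal I$-valued cocycle. By the claim there is an $\mathcal I$-valued cochain $b$ such that $c-b$ glues to a function $f_1\in A^2$ with $\|f_1\|\lesssim\|Rf\|$. Since $f-f_1\in M$, we get $\|f\|\le\|f_1\|\lesssim\|Rf\|$. ∎

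By Lemma 2 and Proposition 4, $M$ is the closure of the sections of $\mathcal I$ defined near $\overline\Omega$. So on the ball our setting includes the closure of every polynomial submodule.

## 4. Proof of Theorem A

### 4.1 Counting

Let $Y$ be an analytic set of pure dimension $k\ge1$ near $\overline\Omega$, and let $\nabla$ be the Euclidean gradient along $Y$. If $v$ is smooth and real and $\psi\ge0$ is a test function, then
$$\int_{Y\cap\{|v|\le s\}}\psi|\nabla v|^2\lesssim_v s\int_Y\big(\psi+|\nabla\psi||\nabla v|\big). \tag{6}$$
This is Stokes' theorem for $h(v)\,\psi\,d^cv\wedge(dd^c|z|^2)^{k-1}$, where $h'\ge0$, $h'=1$ on $[-s,s]$, and $|h|\le2s$.

If $Y$ meets $B_a$, then Lelong's inequality shows that $Y\cap2B_a$ has volume $\gtrsim1$ in the metric $|\cdot|_z$. The density of this volume is comparable to $\delta^{-k}+\delta^{-k-1}|\nabla\rho|^2$. So (6) with $v=\rho$ gives
$$\#\{a:\ \eta\le\delta(a)\le2\eta,\ B_a\cap Y\neq\emptyset,\ \psi=1\text{ on }Y\cap2B_a\}\lesssim\eta^{-k}\int_Y\big(\psi+|\nabla\psi||\nabla\rho|\big). \tag{7}$$
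Taking $\psi=1$ on $\overline\Omega$ and summing over components and dyadic scales yields
$$\#\{a\in\Gamma:\delta(a)\ge\eta\}\lesssim\eta^{-d}. \tag{8}$$

### 4.2 Schatten estimates

For a family of functions $g=(g_a)_{a\in\Gamma}$, put $R[g]f=(R_a(g_af))_a$.

**Lemma 5.** *Let $p\ge1$, $\kappa\ge0$ and $\kappa\max(p,2)<\gamma$. If $|g_a|\le c_a\Lambda(\cdot,a)^\kappa$, then $\|R[g]\|_p\lesssim\|c\|_{\ell^p}$.*

*Proof.* The kernel of $\Pi$ is $O(\Phi^{-\gamma})$. This follows from the Fefferman–Boutet de Monvel–Sjöstrand expansion, proved for all $t>-1$ in [E].

Let $\hat R[g]f=(\Pi(g_af)|_{2B_a})_a$, and let $\nu_a=\delta(a)^\gamma\Phi(\cdot,a)^{-2\gamma}\mu$. Schur's test and a direct computation give
$$\|\hat R[g]\|\lesssim\sup_a\|g_a\|_\infty,\qquad\|\hat R[g]\|_2^2\lesssim\sum_a\int|g_a|^2\,d\nu_a .$$
By (3), $\int\Lambda(\cdot,a)^b\,d\nu_a\lesssim1$ for $b<\gamma$. Interpolation proves the lemma for $p\ge2$.

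For $p\le2$, use $\|R[g]\|_p^p\le\sum\|R_ag_a\|_p^p$. Restriction of holomorphic functions from $2B_a$ to $B_a$ is uniformly Hilbert–Schmidt. Hence $\|R_ag_a\|_1\lesssim\|g_a\|_{L^2(\nu_a)}\lesssim c_a$. ∎

Let a function $f$ act on the $a$-th summand of $\mathcal L$ by the scalar $f(a)$. Then $[R,f]=R[(f-f(a))_a]$. If $f$ is Lipschitz, then $|f-f(a)|\lesssim\delta(a)^{1/2}\Lambda(\cdot,a)^{1/2}$.

By Lemma 5, the linear map $c\mapsto R[c_a\delta(a)^{-1/2}(f-f(a))]$ is bounded from $\ell^p$ to $\mathcal S^p$ for $1\le p<2\gamma$. By (8), $(\delta(a)^{1/2})\in\ell^{2d,\infty}$. Since $1<2d<2\gamma$, real interpolation gives $[R,f]\in\mathcal S^{2d,\infty}$.

By Proposition 4, the spectrum of $G=R^*R$ lies in $\{0\}\cup[c,C]$, and $P$ is the spectral projection for $[c,C]$. Therefore
$$[P,f]=\frac1{2\pi i}\oint(\lambda-G)^{-1}\big(R^*[R,f]+[R^*,f]R\big)(\lambda-G)^{-1}\,d\lambda \tag{9}$$
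belongs to $\mathcal S^{2d,\infty}$. The second estimate in Theorem A follows from
$$T_fT_g-T_{fg}=P[P,f][P,g]. \tag{10}$$

Write $\mathcal S^{b+}=\bigcap_{p>b}\mathcal S^p$. The set $\Gamma$ accumulates only on $X$. If a Lipschitz function $f$ vanishes near $X$, then $f(a)=0$ for all but finitely many $a$. Thus $Rf$, and hence $Pf$, lies in $\mathcal S^{2d+}$. By approximation, $T_f$ is compact for every continuous $f$ vanishing on $X$. This proves Theorem A. ∎

We record a consequence. For smooth $f$ and $b$,
$$T_f\in\mathcal S^{d+}\quad\text{if $f=0$ near $X$, or if $f$ is $b\rho$, $bh$ or $b\bar h$ with $h\in\operatorname{Ann}\mathcal F$.} \tag{11}$$
In the first case, factor $f$ into two functions vanishing near $X$. For $b\rho$, Lemma 5 gives $P\delta^{1/2}\in\mathcal S^{2d+}$. For $bh$ and $b\bar h$, use $T_h=0$ and (10).

## 5. Proof of Theorem B

We recall Alexander duality for K-homology [BDF, KKS]; see [L] for its use with Koszul complexes. The cohomology groups below are representable K-theory, and the following descriptions fix our signs.

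* We have $K_0(W)\cong K^0(\Omega,\Omega\setminus W)=K^0(\mathbb C^n\setminus X,\mathbb C^n\setminus\overline W)$. The class $[\mathcal F]$ is by definition the class of a finite locally free resolution of $\mathcal F$.
* We have $K_1(X)\cong K^0(\mathbb C^n\setminus X)/\mathbb Z$. The class $[Q]$ corresponds to the index of the Fredholm family of Koszul complexes $K(z-\lambda;Q)$, $\lambda\notin X$.
* The map $\partial$ corresponds to forgetting supports.

It therefore suffices to show that this family is exact off $\overline W$, and that its relative index over $\Omega$ is the class of a resolution of $\mathcal F$.

*Points outside $\Omega$.* If $\lambda\notin\overline\Omega$, then $1=\sum(z_j-\lambda_j)g_j$ with $g_j\in\mathcal O(\overline\Omega)$, so the complex is exact.

If $\lambda\in\partial\Omega\setminus X$, take $g=v(\cdot,\lambda)$ from (4). It lies in the ideal generated by $z-\lambda$, and $\operatorname{Re}g>0$ on $\overline\Omega\setminus\{\lambda\}$. Thus $T_{\operatorname{Re}g}$ is positive, injective and Fredholm, hence invertible. So $T_g$ is invertible, and the complex is again exact.

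*Points in $\Omega$.* For moderate $E$ and $\lambda\in\Omega$, evaluation at $\lambda$ is a quasi-isomorphism $K(z-\lambda;A(E))\to E$. To see this, use Lemma 2 to replace $A(E)$ by $\mathcal D^\bullet(E)$. On forms vanishing near $\lambda$, the Koszul complex is contracted using $\overline{(z-\lambda)}/|z-\lambda|^2$. So we may pass to germs at $\lambda$. By the Dolbeault lemma we may then pass to $\mathcal O_\lambda\otimes E$, where the assertion is standard.

With Proposition 4, we obtain quasi-isomorphisms, norm continuous in $\lambda\in\Omega$,
$$K(z-\lambda;Q)\ \longleftarrow\ \operatorname{Tot}K(z-\lambda;A(E_\bullet))\ \longrightarrow\ E_\bullet(\lambda).$$
All three complexes are exact in degrees above $n$. Their canonical truncations at degree $n$ are Fredholm complexes of Hilbert bundles, and quasi-isomorphic such complexes have the same relative index [S]. The truncation on the right is a finite locally free resolution of $\mathcal F$. ∎

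**From now on $\mathcal F$ is generically reduced.** Choose an analytic set $Z\subset V$ of dimension less than $d$ such that $V\setminus Z$ is a $d$-manifold on which $\mathcal F$ is a locally free $\mathcal O_V$-module.

Let $c_1,\dots,c_{2d}$ be self-adjoint Clifford generators on the graded spinor space. For real $F=(f_1,\dots,f_{2d})$, put $D_F=\sum c_j\otimes T_{f_j}$.

**Corollary 6.** *If $F$ is smooth and $|F|=1$ near $X$, then*
$$\int_{\mathcal F}df_1\wedge\dots\wedge df_{2d}=\pm\frac{\pi^d}{d!}\operatorname{ind}D_F^+,$$
*with a sign depending only on $n$ and $d$.*

*Proof.* Let $|y|\ne1$. The Clifford symbol of $F-y$ defines a class in $K^1(X)$. Its pairing with $[Q]$ is $\operatorname{ind}D_F^+$ if $|y|<1$, and is $0$ if $|y|>1$. By Theorem B, this equals, up to sign, the pairing of $[\mathcal F]$ with the pullback of the Bott class by $F-y$.

For almost every $y$, the support of this pullback in $W$ consists of finitely many regular points of $F|_{W\setminus Z}$. Near each of them, $\mathcal F$ is resolved by $m_Y$ copies of the Koszul complex of $V$, which represents the Thom class. So each point contributes $m_Y$ times the sign of the Jacobian. Integrate over $y$ and use the area formula. ∎

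## 6. The antisymmetric sum is trace class

### 6.1 The degenerate set is small

Let the functions $h_i$ generate $\operatorname{Ann}\mathcal F$, and let the holomorphic functions $k_l$ have common zero set $Z$. Consider the finitely many forms
$$\eta_I=k_l\,dh_{i_1}\wedge\dots\wedge dh_{i_{n-d}},\qquad\omega_I=\partial\rho\wedge\eta_I .$$
Define Lipschitz functions $J=(\sum|\eta_I|^2)^{1/2}$ and $u=(\sum|\omega_I|^2)^{1/2}$. On $V$, the function $J$ vanishes exactly on $Z$. On $V\setminus Z$ we have $u\approx J|\nabla\rho|$. So $u$ detects both singularities and tangencies.

**Lemma 7.** *There is $\epsilon>0$ such that, for all $p>2d$ and $0<s\le1$,*
$$\sum_{a\in\Gamma:\ u(a)\le s,\ \delta(a)\le s^2}\delta(a)^{p/2}\lesssim_p s^\epsilon .$$
*Also, $W\cap\{u\le s\}$ has $2d$-dimensional volume $O(s^\epsilon)$.*

*Proof.* By (7), components of lower dimension contribute $O(s^2)$. Let $Y$ be the $d$-dimensional part of $V$, and work in a compact neighborhood of $\overline\Omega$. Let $Z_\varrho$ be the $\varrho$-neighborhood of $Z$. It is covered by $O(\varrho^{2-2d})$ balls of radius $2\varrho$, so $\operatorname{vol}(Y\cap Z_\varrho)\lesssim\varrho^2$. By the Łojasiewicz inequality, $J\gtrsim\varrho^L$ on $Y\setminus Z_\varrho$ for some $L$.

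The coefficients of $\partial\varphi\wedge\eta_I$ have the form $\xi\varphi$, for finitely many holomorphic vector fields $\xi$. These fields are tangent to $Y\setminus Z$, and
$$\sum|\xi|^2\approx J^2,\qquad|\xi\rho|\lesssim u,\qquad\bar\xi\xi\rho\gtrsim|\xi|^2 .$$
The last inequality is strict plurisubharmonicity. So at each point of $Y\setminus Z$, one of the functions $v=\operatorname{Re}\xi\rho$ or $v=\operatorname{Im}\xi\rho$ has $|\nabla v|\gtrsim J$. Applying (6) to these functions gives
$$\operatorname{vol}\big((Y\setminus Z_\varrho)\cap\{u\lesssim s\}\big)\lesssim s\varrho^{-2L}.$$

Let $\psi_1$ equal $1$ on $Z_\varrho$, with support in $Z_{2\varrho}$ and gradient $O(1/\varrho)$. Let $\psi_2$ equal $1$ on $\{u\le Cs\}$, with support in $\{u\le2Cs\}$ and gradient $O(1/s)$. Let $\psi$ be $\psi_1+(1-\psi_1)\psi_2$, multiplied by a fixed cutoff equal to $1$ on $\overline\Omega$. Off $Z_\varrho$ we have $|\nabla\rho|\lesssim s\varrho^{-L}$ on the support of $\psi_2$. Hence
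$$\int_Y\big(\psi+|\nabla\psi||\nabla\rho|\big)\lesssim\varrho+s\varrho^{-3L}.$$
Choose $\varrho=s^\epsilon$ with $\epsilon=1/(3L+1)$. This gives the volume bound. For $C$ large, $\psi=1$ on $2B_a$ for each $a$ in the sum. Now sum (7) over dyadic $\eta$. ∎

### 6.2 A first-order calculus

Since $\gamma>d$, we can fix $\kappa\in(\frac12,1)$ with $2d\kappa<\gamma$. Fix $p_0\in(d/\kappa,2d)$. Then fix $p_1>2d$ so close to $2d$ that
$$\kappa p_1<\gamma,\qquad p_1\le2p_0,\qquad \frac1q:=\frac1{p_0}+\frac{2d-1}{p_1}>1 .$$
Below, $p$ ranges over $(2d,p_1]$. Constants may depend on $p$, but the exponents $\epsilon,\epsilon'$ and $C$ do not.

Let $x_j$ be the real coordinates. Call an operator $Y$ between any of the spaces $L^2,\mathcal L$ *regular* if the following hold.

1. $\|[Y,f]\|_p\lesssim\|f\|_{\rm Lip}$.
2. $\|[[Y,f],g]\|_{p_0}\lesssim\|f\|_{\rm Lip}\|g\|_{\rm Lip}$.
3. $\|[Y,f]-\sum(\partial_{x_j}f)[Y,x_j]\|_{p_0}\lesssim\|f\|_{C^2}$.
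4. $\sum\alpha_j[Y,x_j]\in\mathcal S^{p_0}$ when $\sum\alpha_jdx_j$ is $\partial\rho$ or $\bar\partial\rho$.

The operator $R$ is regular. Indeed, in conditions 2–4 the operator has the form $R[g]$ with $|g_a|\lesssim\Phi(\cdot,a)\lesssim\delta(a)^\kappa\Lambda(\cdot,a)^\kappa$, so Lemma 5 and (8) apply.

Regularity passes to adjoints, products and inverses. This follows from the Leibniz rule, because a product of two $\mathcal S^p$ operators lies in $\mathcal S^{p_0}$. By the Cauchy integral, $P$ is regular.

**Proposition 8.** *There is $q'<1$ such that $\|[T_{f_1},\dots,T_{f_{2d}}]\|_{q'}\lesssim\prod\|f_j\|_{C^2}$.*

*Proof.* Extend operators on $Q$ by zero to $L^2$. By (10), and because $P$ commutes with $[P,f][P,g]$,
$$[T_{f_1},\dots,T_{f_{2d}}]=\sum_\pi\operatorname{sgn}(\pi)\,P[P,f_{\pi(1)}]\cdots[P,f_{\pi(2d)}]. \tag{12}$$
Let $A_K$ be this operator for the coordinate functions $x_k$, $k\in K$. For a $2d$-form, put $\mathcal A(\sum\alpha_Kdx_K)=\sum\alpha_KA_K$.

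Apply condition 3 to each factor of (12), and move the coefficients to the left using conditions 1 and 2. Each error has one factor in $\mathcal S^{p_0}$ and $2d-1$ factors in $\mathcal S^{p_1}$. So (12) differs from $\mathcal A(df_1\wedge\dots\wedge df_{2d})$ by an operator of $\mathcal S^q$ quasi-norm $\lesssim\prod\|f_j\|_{C^2}$. It remains to show that $A_K\in\mathcal S^{q'}$ for some $q'<1$.

The same manipulation shows that $\mathcal A(\alpha\wedge\beta)\in\mathcal S^q$ for all smooth $\beta$, whenever $\alpha$ is one of $\partial\rho,\bar\partial\rho,dh_i,d\bar h_i$. Here we use condition 4 and $T_{h_i}=0$.

The form $\omega_I\wedge\bar\omega_I\wedge dx_K$ has degree $2n+2$, so it vanishes. Contracting it with $\omega_I\wedge\bar\omega_I$ expresses $|\omega_I|^4dx_K$ as a sum of such products $\alpha\wedge\beta$. Hence $u^4A_K\in\mathcal S^q$.

Let $\chi_s=\chi(u^2/s^2)$, where $\chi$ is smooth, equals $1$ near $0$, and vanishes on $[1,\infty)$. Then $\|(1-\chi_s)A_K\|_q\lesssim s^{-4}$.

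To treat $\chi_sA_K$, insert (9) for the first commutator in (12). Move $\chi_s$ until it appears as $\chi_s[R,x_j]$ or the adjoint of this. By conditions 1 and 2, the error is $O(1/s)$ in $\mathcal S^q$. Now split the rows of $\chi_s[R,x_j]$ into two groups.

* By Lemmas 5 and 7, the rows with $\delta(a)\le s^2$ have $\mathcal S^p$ norm $\lesssim_p s^{\epsilon/p_1}$.
* By Lemma 5 and (8), the other rows have $\mathcal S^{p_0}$ norm $\lesssim s^{-2d}$.

Thus, for each $s\in(0,1]$,
$$A_K=A'+A'',\qquad\|A'\|_{p/(2d)}\lesssim_p s^{\epsilon/p_1},\qquad\|A''\|_q\lesssim s^{-C}.$$
It follows that
$$s_{2k}(A_K)\lesssim_p s^{\epsilon/p_1}k^{-2d/p}+s^{-C}k^{-1/q}.$$
Take $s=k^{-b}$ with $0<Cb<1/q-1$. Then take $p$ so close to $2d$ that $b\epsilon/p_1+2d/p>1$. We get $s_k(A_K)=O(k^{-1-c})$ with $c>0$. ∎

## 7. The value of the trace

Put $\tau(f_1,\dots,f_{2d})=\operatorname{Tr}[T_{f_1},\dots,T_{f_{2d}}]$. This form is alternating and $C^2$-continuous, and it vanishes if one entry is constant. By density it suffices to prove Theorem C for smooth functions.

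**Lemma 9.** *(a) If $B_j\in\mathcal S^{1+}$ and $\sum[T_{f_j},B_j]$ is trace class, then its trace is zero.*

*(b) If $T_{f_1}\in\mathcal S^{d+}$, then $\tau(f_1,\dots,f_{2d})=0$.*

*(c) If $F$ is real and $|F|=1$ near $X$, then $\tau(F)$ is a nonzero multiple of $\operatorname{ind}D_F^+$, with a factor depending only on $d$.*

*Proof.* (a) Choose $\phi_k\in C_c^\infty(\Omega)$ with $0\le\phi_k\uparrow1$. The operators $T_{\phi_k}$ are trace class and converge strongly to $1$. So the trace equals $\lim_k\sum_j\operatorname{Tr}([T_{\phi_k},T_{f_j}]B_j)$. We have
$$[T_{\phi_k},T_f]=Pf(1-P)(\phi_k-1)P-P(\phi_k-1)(1-P)fP .$$
This tends to $0$ in $\mathcal S^p$, so Hölder's inequality gives (a).

(b) Introduce exterior variables $e_j$, and put $\mathbf K=e_1T_{f_1}$ and $\mathbf T=\sum_{j\ge2}e_jT_{f_j}$. The antisymmetric sum is the top coefficient of $(\mathbf T+\mathbf K)^{2d}$. This is also the top coefficient of
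$$\mathbf T\mathbf Y+\mathbf Y\mathbf T,\qquad\mathbf Y=\sum_{i=0}^{d-1}\mathbf T^{2i}\,\mathbf K\,\mathbf T^{2(d-1-i)}. \tag{13}$$
The coefficients of $\mathbf T^2$ are commutators. So $\mathbf Y$ is odd with coefficients in $\mathcal S^{1+}$, and (a) applies.

(c) Write $D=D_F$ and
$$N=1-D^2=1-\sum T_{f_j}^2-\sum_{i\ne j}c_ic_jT_{f_i}T_{f_j}.$$
By (10) and (11), $N\in\mathcal S^{d+}$. Calderón's formula gives $\operatorname{ind}D^+=\operatorname{Tr}\operatorname{str}N^{d+1}$, where $\operatorname{str}$ is the supertrace over the spinors.

A product of at most $2d$ Clifford generators has zero supertrace unless all $2d$ generators occur. Therefore
$$\operatorname{str}N^d=(-1)^d\operatorname{str}(c_1\cdots c_{2d})\,[T_{f_1},\dots,T_{f_{2d}}].$$
On the other hand, $N^d-N^{d+1}=\frac12(DY+YD)$ with $Y=DN^d\in\mathcal S^{1+}$. Its supertrace is $\frac12\sum[T_{f_j},\operatorname{str}(c_jY)]$. This operator is trace class by Proposition 8, so its trace is zero by (a). ∎

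By Lemma 9(c) and Corollary 6, there is a constant $b_{n,d}$, depending only on $n$ and $d$, such that
$$\tau(F)=b_{n,d}\int_{\mathcal F}df_1\wedge\dots\wedge df_{2d}\qquad\text{whenever }|F|=1\text{ near }X. \tag{14}$$
We now remove the restriction on $F$.

**Step 1. $\tau$ is a current.** For real $f_j$ and small $s_j$, consider
$$F=\Big(\big(1-\textstyle\sum_{j\ge2}s_j^2f_j^2\big)^{1/2},\ s_2f_2,\ \dots,\ s_{2d}f_{2d}\Big).$$
Then $D_F$ is invertible, so $\tau(F)=0$. Expanding in the $s_j$ gives $\tau(f_2^2,f_2,f_3,\dots)=0$. Polarization yields
$$\tau(h,fg,\dots)=\tau(hf,g,\dots)+\tau(hg,f,\dots).$$
Define a $(2d-1)$-dimensional current on $\mathbb C^n$ by $\mathcal C(f\,dx_K)=\tau(f,x_K)$. The Leibniz rule above gives
$$\tau(f_1,\dots,f_{2d})=\mathcal C(f_1\,df_2\wedge\dots\wedge df_{2d}),$$
first for polynomials and then by continuity. The current $\mathcal C$ is closed because $\tau(1,\dots)=0$. By (11) and Lemma 9(b), it is supported in $X$ and is annihilated by $\rho$, $h_i$ and $\bar h_i$.

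Put
$$\sigma(\alpha)=\mathcal C(\alpha)-b_{n,d}\int_{\mathcal F}d\alpha .$$
This is a closed current supported in $X$. We must show that $\sigma=0$.

We use the following elementary fact. Suppose a closed $(2d-1)$-current is annihilated by local defining functions $v_i$ of a submanifold. Then it is also annihilated by the $dv_i$, so it is a current on that submanifold. It is therefore zero if the submanifold has dimension less than $2d-1$. If the dimension is $2d-1$, it is locally a constant multiple of integration.

**Step 2. $\operatorname{supp}\sigma\subset\{u=0\}$.** Near a point $x\in X$ with $u(x)\ne0$, the set $X$ is a $(2d-1)$-manifold defined by $\rho$ and the $h_i$. So $\sigma=c[X]$ near $x$.

Choose $F$ that maps a small disc of $X$ about $x$ onto the unit sphere with degree one. We can take $F$ sphere-valued near $X$ and constant near the rest of $X$. Then $\int_Xf_1\,df_2\wedge\dots\wedge df_{2d}\ne0$, so (14) forces $c=0$.

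**Step 3. If a smooth real function $v$ vanishes on $\operatorname{supp}\sigma$, then $v\sigma=0$.** Choose $\vartheta\in C_c^\infty(\mathbb R)$ with $\vartheta(x)=x$ near $0$. For a test function $\phi$ and small $r$, put
$$g=\phi\, r\,\vartheta(v/r)\,\chi(u^2/r^2).$$
By Step 2, $g=\phi v$ near $\operatorname{supp}\sigma$. So it suffices to show that $\sigma(g\,dx_K)\to0$ as $r\to0$. We have
$$|g|\lesssim r,\qquad\|g\|_{\rm Lip}\lesssim1,\qquad\|g\|_{C^2}\lesssim1/r,\qquad\operatorname{supp}g\subset\{u\le r\}.$$
The integral term in $\sigma$ tends to $0$ by the volume bound in Lemma 7.

For the trace term, put $s=r^{1/4}$. We bound $|g-g(a)|\le c_a\Lambda(\cdot,a)^\kappa$ in three cases.

* If $\delta(a)>r$, take $c_a\lesssim r$. By (8), these terms have $\ell^p$ norm $\lesssim r^{1/2}$.
* If $\delta(a)\le r$ and $u(a)\le s$, take $c_a\lesssim\delta(a)^{1/2}$. By Lemma 7, these terms have $\ell^p$ norm $\lesssim_p s^{\epsilon/p_1}$.
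* If $\delta(a)\le r$ and $u(a)>s$, then $g(a)=0$, and $\Phi(\cdot,a)\gtrsim s^2$ on $\operatorname{supp}g$. Hence $|g|\lesssim\Phi^{1/2}\lesssim s^{1-2\kappa}\Phi^\kappa$. Take $c_a\lesssim s^{1-2\kappa}\delta(a)^\kappa\le s^{2\kappa-1}\delta(a)^{1/2}$.

By Lemma 5 and (9), $\|[P,g]\|_p\lesssim_p r^{\epsilon'}$ with $\epsilon'>0$ independent of $p$. Let $A$ be the antisymmetric sum of $T_g$ and the $T_{x_k}$, $k\in K$. By (12) and Proposition 8,
$$\|A\|_{p/(2d)}\lesssim_p r^{\epsilon'},\qquad\|A\|_{q'}\lesssim1/r .$$
Hölder's inequality gives $\|A\|_1\lesssim_p r^{(1-\lambda)\epsilon'-\lambda}$, where $1=(1-\lambda)2d/p+\lambda/q'$. As $p\downarrow2d$ we have $\lambda\to0$. So the exponent is positive for $p$ close to $2d$, which proves Step 3.

**Step 4. $\sigma=0$.** Let $x\in\operatorname{supp}\sigma\setminus Z$. Near $x$, the support lies in the critical set of $\rho|_V$. The real Hessian of $\rho|_V$ at $x$ has at least $d$ positive eigenvalues. So the critical set lies locally in a real submanifold of dimension $d$.

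If $d\ge2$, then $d<2d-1$, and Step 3 gives $\sigma=0$ near $x$. If $d=1$, choose coordinates on $V$ with $\partial_1^2\rho>0$. Then $\sigma$ is a constant multiple of the curve $\{\partial_1\rho=0\}$. If the constant were nonzero, $\rho$ would vanish on this curve. Then $\rho\ge0$ on $V$ near $x$, contradicting $x\in\overline W$.

Hence $\operatorname{supp}\sigma\subset Z$. The regular part of $Z$ has real dimension at most $2d-2$, so $\operatorname{supp}\sigma\subset\operatorname{Sing}Z$. Repeating this argument gives $\sigma=0$.

**Step 5. The constant.** Take the unit ball, $t=0$, and $\mathcal I=(z_{d+1},\dots,z_n)$. Then $Q$ is the Bergman space of weight $n-d$ on the ball of $\mathbb C^d$. For symbols depending on $z_1,\dots,z_d$, the operator $T_f$ is the usual Toeplitz operator. The formula of Theorem C holds in this case by [TWZ, Theorem 1.2]. Hence $b_{n,d}=d!/(2\pi i)^d$, and Theorem C is proved. ∎

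## 8. Proof of Corollary D

On each homogeneous degree, the given norm is proportional to the unweighted Bergman norm. So $S_j$ is unitarily equivalent to $T_{z_j}(1+\varphi(N))$ on the Bergman quotient $Q$. Here $N$ is the degree operator and
$$\varphi(k)=\Big(\frac{k+n+1}{k+\alpha}\Big)^{1/2}-1 .$$
We have $\varphi(k)=O(k^{-1})$ and $\varphi(k+1)-\varphi(k)=O(k^{-2})$. The degree $k$ part of $Q$ has dimension $O(k^{d-1})$.

Let $\mathfrak A$ be the algebra generated by $\varphi(N)$ and the $T_f$ with $f$ smooth. Its commutators lie in $\mathcal S^{d+}$. Let $\mathfrak K$ consist of those $K\in\mathfrak A\cap\mathcal S^{d+}$ whose commutators with $\mathfrak A$ lie in $\bigcup_{b<d}\mathcal S^b$. This is an ideal of $\mathfrak A$. It contains $\varphi(N)$, and by regularity of $P$ it contains the operators (10). Hence $f_j(S,S^*)\in T_{f_j}+\mathfrak K$.

Change one entry of the antisymmetric sum at a time. Up to sign, each difference has the form $[K,Y_2,\dots,Y_{2d}]$, with $Y_j=T_{f_j}+K_j$ and $K,K_j\in\mathfrak K$. It is a sum of products of $d$ commutators, one of which involves $K$, so it is trace class.

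As in (13), this difference equals $\sum[Y_j,B_j]$ with $B_j\in\mathcal S^{1+}$. Each $[K_j,B_j]$ is trace class with trace zero, by Hölder's inequality. The remaining sum has trace zero by Lemma 9(a). The corollary now follows from Theorem C. ∎
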